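# Area-minimizing currents whose singular set has infinite $\mathcal H^{m-2}$ measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every dimension $m\ge3$ and every codimension at least $3$, we construct a calibrated $m$-current in a smooth Riemannian metric whose interior singular set does not have locally finite $\mathcal H^{m-2}$ measure. The flat singular points of density $2$ already have infinite measure, and their Minkowski dimension can be arbitrarily close to $m$.

## 1. Introduction

Let $T$ be an $m$-dimensional area-minimizing integral current in a smooth Riemannian manifold. An interior point of its support is *regular* if, near that point, $T$ is a multiple of a smooth embedded submanifold. The other interior points form $\operatorname{Sing}T$. A singular point is *flat* if some tangent cone there is a multiple of a plane. We write $\mathfrak F_Q(T)$ for the set of flat singular points of density $Q$.

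Almgren [1] proved that $\operatorname{Sing}T$ has Hausdorff dimension at most $m-2$; see also De Lellis–Spadaro [6]. The following question has remained open; see [5, Part I, Introduction] and [2, §1.1 and Remark 1.6].

> Does $\operatorname{Sing}T$ have locally finite $\mathcal H^{m-2}$ measure?

The best previous results are these.

- The answer is yes for $m=2$ (Chang [3]; De Lellis–Spadaro–Spolaor [7]). In codimension one, even the $(m-7)$-dimensional Minkowski content is locally finite (Naber–Valtorta [15]).
- The singular set is countably $(m-2)$-rectifiable (De Lellis–Minter–Skorobogatova [5]; Krummel–Wickramasekera [11]). The latter authors also obtain finite decompositions into pieces of locally finite measure. These pieces need not be closed, so this does not answer the question.
- Near a flat singular point of density $Q$, the set $\mathfrak F_Q(T)$ has finite $\mathcal H^{m-2}$ measure (Caldini–Skorobogatova [2]).
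- The singular points of density at least $Q$ have upper Minkowski dimension at most $m-2$ in any compact interior set containing no singular point of density at least $Q+1$ (Skorobogatova [18]).
- In smooth metrics the singular set can be fractal (Liu [13], following Simon's stable examples [17]). Those singular sets lie in submanifolds of dimension at most $m-2$ and have locally finite $\mathcal H^{m-2}$ measure.

We answer the question negatively.

**Theorem 1.** *Let $m\ge3$, $\bar n\ge3$ and $\varepsilon>0$. There are a ball $\mathbf B\subset\mathbb R^{m+\bar n}$ centered at $0$, a $C^\infty$ metric $g$ on $\mathbf B$, and an integral $m$-current $T$ with no boundary in $\mathbf B$, such that:*

1. *$g$ is Euclidean to infinite order at $0$.*
2. *$T$ is calibrated by a smooth closed form, and hence is area-minimizing.*
3. *For every $r>0$,*
$$\mathcal H^{m-2}\big(\mathfrak F_2(T)\cap \mathbf B_r\big)=\infty,\qquad \underline{\dim}_{\rm Mink}\big(\mathfrak F_2(T)\cap\mathbf B_r\big)>m-\varepsilon .$$

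Thus the density restrictions in [2] and [18] cannot be removed. In particular, Almgren's bound fails for the Minkowski dimension of the full singular set. The flat singular points that we exhibit are tangential intersections of two smooth sheets. We do not settle the question for real-analytic metrics or in codimension two.

**Method.** We build on the construction by De Lellis, Hirsch, Lihn and Spolaor [4] of a stationary varifold with infinite topology. They use a function with infinitely many plateaus to create exactly Euclidean regions. In these regions they insert necks so small that the gluing errors vanish to infinite order. One correction of the metric then makes two sheets minimal at once, even where the sheets intersect.

Here the necks serve a different purpose. Two nearly coincident special Lagrangian sheets in $\mathbb C^3$ differ by approximately $\nabla h$, with $h$ harmonic. A neck joining one of them to a third sheet acts as a point charge for $h$. We arrange the charges into nested Faraday cages. The cages screen the regions between them from one another, so that $h$ can be a different, increasingly complicated polynomial in each region.

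The device of switching between harmonic functions where one dominates the other goes back to Pliś [16]. Lifting one calibrated plane off another along their common line appears in [13].

## 2. Reduction to two propositions

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

A *gauge* on an open set $D\subset\mathbb R^3$ is a positive function $\nu$ such that $\nu^2$ and each of its derivatives are bounded. A smooth function of $x\in D$, or of $(x,y)\in D\times\mathbb R^3$, is called

- *negligible* if it and each of its derivatives are $O(\nu(x)^j)$ for every $j$;
- *moderate* if it and each of its derivatives are $O(\nu(x)^{-j})$ for some $j$, which may depend on the derivative.

The product of a moderate and a negligible function is negligible. More generally, suppose that $\Xi$ is smooth on a product of closed balls and $\Xi(\cdot,0)=0$. If $F_1$ is moderate, $F_2$ is negligible, and they take values in these balls, then $\Xi(F_1,F_2)$ is negligible.

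Let $B\subset\mathbb R^3$ be a ball centered at $0$, and let $\Gamma_1,\dots,\Gamma_J$ be distinct lines through $0$. Let $\mathcal P\subset\bigcup_j\Gamma_j$ be a set of *poles*, and let $\gamma>0$. Put
$$\kappa(x)=e^{-|x|^{-\gamma}},\qquad \rho_p=|p|^{10\gamma+2},\qquad D=B\setminus\Big(\{0\}\cup\bigcup_{p\in\mathcal P}\overline B(p,\rho_p)\Big).$$
We require the balls $B(p,10\rho_p)$ to be disjoint and contained in $B\setminus\{0\}$. On each of them, $\kappa$ is uniformly comparable to $\kappa(p)$. Unless stated otherwise, the gauge is $\kappa$.

**Definition.** A smooth function $h$ on $B\setminus(\mathcal P\cup\{0\})$ is an *admissible potential* if:

- **(A1)** On $D$, $h$ is negligible and $\Delta h=\mathbf b\cdot\nabla h$ for a negligible vector field $\mathbf b$.
- **(A2)** On $B(p,10\rho_p)$ we have $h=q_p/|x-p|+h_p$, where $q_p\neq0$, $h_p$ is harmonic, and $|h_p|\le |q_p|/(100\rho_p)$.
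- **(A3)** Consecutive poles on a ray from $0$ have charges $q_p$ of opposite signs.

For an integer $M\ge2$, let $Z(M)$ be the union of the $M^2$ circles
$$x_3=i/M,\qquad \sqrt{x_1^2+x_2^2}=4+j/M,\qquad 0\le i,j<M.$$

**Proposition A.** *Let $M_0\ge4$ be an integer and $Z_k=16^{-k}Z(M_0^k)$. There is an admissible potential $h$ such that, for all large $k$, both $\nabla h$ and $D^2h$ vanish on $Z_k$. Moreover, $h$ is a nonconstant polynomial on a neighborhood of $Z_k$ that misses the balls $B(p,10\rho_p)$.*

**Proposition B.** *Let $h$ be admissible. On a ball $\mathbf B\subset\mathbb R^3_x\times\mathbb R^3_y$ about $0$ there are a smooth metric, Euclidean to infinite order at $0$, a smooth calibration, and a calibrated integral $3$-current $T$ with no boundary in $\mathbf B$, with the following property.*

*Near every $(x,0)\in\mathbf B$ with $x\notin\{0\}\cup\bigcup_p B(p,10\rho_p)$, the current $T$ is the sum of the equally oriented graphs $y=0$ and $y=\mathsf M\nabla h$. Here $\mathsf M$ is a smooth field of invertible matrices.*

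**Proof of Theorem 1.** First let $m=\bar n=3$, and apply the two propositions. Let $k$ be large and $x\in Z_k$. The two graphs are tangent at $(x,0)$, so the tangent cone there is a plane of multiplicity $2$. Arbitrarily close to $x$ there are points where $\nabla h\ne0$, and over those points $T$ has density $1$. Hence $Z_k\times\{0\}\subset\mathfrak F_2(T)$.

The sets $Z_k$ are disjoint, shrink to $0$, and have length at least $8\pi(M_0^2/16)^k\ge8\pi$. This gives infinite measure in every $\mathbf B_r$.

Moreover, $Z_k$ contains $M_0^{3k}$ points at mutual distance at least $(16M_0)^{-k}$. The lower Minkowski dimension is therefore at least $3\log M_0/\log(16M_0)$. This exceeds $3-\varepsilon$ when $M_0$ is large.

In general, take $T\times\mathbb R^{m-3}\times\{0\}$ in the Riemannian product with $\mathbb R^{m-3}\times\mathbb R^{\bar n-3}$, and restrict to a ball. This current is calibrated by the wedge product of the original calibration with the volume form of $\mathbb R^{m-3}$. ∎

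## 3. A Faraday cage

**Lemma 2.** *For every sufficiently small $\ell>0$ there are pairwise non-parallel unit vectors $e_1,\dots,e_J$ with the following properties. The polyhedron*
$$\mathcal O=\{x:\ x\cdot e_j\le1\text{ for all }j\}$$
*has boundary in $\{1\le|x|\le1.1\}$. For every large even $n$, there is a finite sum $W_n$ of point charges $q/|x-p|$ such that:*

*(a) There are $2n$ poles on each segment $I_j=[1-\ell,1+\ell]e_j$, and no others. They have spacing $\ell/n$ and distance at least $\ell/(2n)$ from $\partial\mathcal O$. Their signs alternate along each segment, the innermost is positive, and $5^{-n}\le|q|\le1$.*

*(b) $|W_n(x)|\le J\big(\ell/\operatorname{dist}(x,\bigcup_j I_j)\big)^{2n}$.*

*(c) For each pole, $\big|W_n-q/|x-p|\big|\le Cn^3|q|$ on $B(p,\ell/(8n))$.*

*(d) Within distance $n^{-2}$ of $\partial\mathcal O$,*
$$|\nabla W_n|\ge40^{-2n},\qquad |\partial^\beta W_n|\le C_\beta n^{|\beta|}|\nabla W_n|\quad\text{for every multi-index }\beta.$$

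*The constants may depend on $\ell$, but not on $n$.*

**Proof.** In Steps 1 and 2, constants are independent of both $\ell$ and $n$.

*Step 1: one row of charges.* Let $a$ range over $\{\pm\frac12,\pm\frac32,\dots,\pm(n-\frac12)\}$. Put $\Pi=\prod_a|a|$ and
$$f(\zeta)=\frac{\Pi}{\prod_a(\zeta-a)}=\sum_a\frac{c_a}{\zeta-a}.$$
The residues alternate in sign, and the leftmost is negative. Their moduli are $\Pi/(j!(2n-1-j)!)$ for $0\le j<2n$. Since $\frac14(n-1)!^2\le\Pi\le n!^2$, we have
$$4^{-n}/(2n)\le|c_a|\le n.\tag{1}$$

Use cylindrical coordinates on $\mathbb R^3$, with axial coordinate $t$ and distance $r$ from the axis. Define
$$U(t,r)=-\sum_a\frac{c_a}{\sqrt{(t-a)^2+r^2}}=\frac2\pi\int_0^\infty\frac{\operatorname{Im}f(t+i\tau)}{\tau}\,dv,\qquad \tau=\sqrt{r^2+v^2}.\tag{2}$$
The second equality follows by integrating each partial fraction.

The sum in (2) is $\Pi$ times a divided difference, of order $2n-1$, of the function $a\mapsto((t-a)^2+r^2)^{-1/2}$. Its $j$-th derivative is at most $j!\,((t-a)^2+r^2)^{-(j+1)/2}$ in modulus, because Legendre polynomials are bounded by $1$ on $[-1,1]$. Hence, if $d$ is the distance to the axial segment $[-n,n]$,
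$$|U|\le(n/d)^{2n}.\tag{3}$$

For $|\zeta-a|\le\frac12$ we have
$$|(\zeta-a)f(\zeta)|\le|c_a|\prod_{a'\ne a}\Big(1-\frac1{2|a-a'|}\Big)^{-1}\le Cn^2|c_a|.$$
The left side decreases as $|\operatorname{Im}\zeta|$ grows, so the same bound holds on the strip $|\operatorname{Re}\zeta-a|\le\frac12$. The function $f-c_a/(\zeta-a)$ is holomorphic on this strip and real on the real axis. For $|t-a|\le\frac18$, its imaginary part at $t+i\tau$ is therefore at most $Cn^2|c_a|\tau/(1+\tau^2)$ in modulus. By (2),
$$\Big|U+\frac{c_a}{\sqrt{(t-a)^2+r^2}}\Big|\le Cn^2|c_a|\qquad\text{for }|t-a|\le\tfrac18.\tag{4}$$

*Step 2: the field near the middle plane.* Put
$$F(\tau)=f(i\tau)=\prod_{a>0}(1+\tau^2/a^2)^{-1},\qquad \mu(r)=\frac{F(r)}{\sqrt{1+r}},\qquad \lambda=-\frac{F'}F=\sum_a\frac{\tau}{\tau^2+a^2}.$$
Then $0\le\lambda\le\pi$. Also $\lambda\ge c\tau/(1+\tau)$ for $\tau\le200n$, and $\lambda\ge n/\tau$ for $\tau\ge n$. In particular $\mu$ decreases, changes by a bounded factor on unit intervals, and
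$$F(r')\le Ce^{-c(r'-r)}F(r),\quad \mu(r')\le Ce^{-c(r'-r)}\mu(r)\qquad(0\le r\le r'\le200n).\tag{5}$$

We claim that
$$\frac{|\operatorname{Im}f(t+i\tau)|}\tau\le \frac{CF(\tau)}{1+\tau}\qquad\text{if }\tau\ge\tfrac14\text{ or }|t|\le\tfrac14 .\tag{6}$$
The function $f$ is even, and
$$\left|\frac{f(\zeta+1)}{f(\zeta)}\right|=\frac{|\zeta-n+\frac12|}{|\zeta+n+\frac12|}\le1\qquad\text{for }\operatorname{Re}\zeta\ge-\tfrac12 .$$
So it suffices to bound $|f|$ when $|t|\le\frac12$. In that part of the region in (6), we have $|\zeta\pm a|\ge c(\tau+|a|)$. Thus $|f'/f|\le\sum_{a>0}2|\zeta|/|\zeta^2-a^2|\le C$, which gives $|f|+|f'|\le CF(\tau)$. This proves (6); for $\tau\le\frac14$ use also that $f$ is real on the real axis.

Let $r\le100n$. We have $\tau-r\ge c\min\{v,v^2/(1+r)\}$. By (5), the part of $\int_0^\infty F(\tau)(1+\tau)^{-1}dv$ where $\tau\le200n$ is at most $C\mu(r)$. The remaining part is at most $CF(200n)\le C\mu(r)$, because $\lambda\ge n/\tau$ there. Now (2), (6) and interior estimates for harmonic functions give, for Cartesian derivatives,
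$$|\partial^\beta U|\le C_\beta\,\mu(r)\qquad\text{if }r\le99n\text{ and either }r\ge1\text{ or }|t|\le\tfrac18.\tag{7}$$

On $t=0$ we have $U=0$, so $\nabla U$ is parallel to the axis. Since $f'(i\tau)=i\lambda F$,
$$U_t(0,r)=\frac2\pi\int_0^\infty\frac{\lambda(\tau)F(\tau)}\tau\,dv\ge c\,\mu(r)\qquad(r\le100n).\tag{8}$$
For the inequality, integrate only over $v\le\sqrt{1+r}$, where $\tau\le r+1$. Finally, $F(13n)\ge\Pi(14n)^{-2n}$ and $14e<40$. Hence, for large $n$,
$$\mu(13n)\ge40^{-2n}.\tag{9}$$

*Step 3: the cage.* Take a maximal $11\ell$-separated subset of the unit sphere and perturb it slightly. This gives pairwise non-parallel vectors $e_j$ that are $10\ell$-separated and $12\ell$-dense. Put $\Lambda=n/\ell$ and
$$t_j=\Lambda(x\cdot e_j-1),\qquad r_j=\Lambda\operatorname{dist}(x,\mathbb Re_j),\qquad U_j(x)=U(t_j,r_j),\qquad W_n=\sum_jU_j.$$
The poles are $(1+a/\Lambda)e_j$, with charges $-c_a/\Lambda$. So (a) follows from (1), and (b) from (3). Near $I_j$, each $U_i$ with $i\ne j$ is at most $7^{-2n}$ in modulus. Together with (4), this gives (c).

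For (d), let $x\in\partial\mathcal O$, and choose $j$ with $x\cdot e_j=1$. Then $e_j$ is a nearest direction to $x/|x|$, so $|x-e_j|\le13\ell$. In particular $1\le|x|\le1.1$, $t_j=0$ and $r_j\le13n$. By (8),
$$e_j\cdot\nabla U_j(x)\ge c\Lambda\mu(r_j).$$

If $|e_i-e_j|>70\ell$, then $|U_i|\le55^{-2n}$ on $B(x,\ell)$ by (3). By (9), each derivative of these terms near $x$ is $o(\mu(r_j))$ as $n\to\infty$.

The number of remaining indices $i\ne j$ is bounded by an absolute constant. For each of them, $4n\le r_i\le83n$ and $0<x\cdot e_i\le1$. Moreover,
$$\frac{r_i^2-r_j^2}{\Lambda^2}=1-(x\cdot e_i)^2\ge\frac{|t_i|}\Lambda .$$
Hence $r_i\ge r_j$ and $|t_i|\le100\ell(r_i-r_j)$. Move from $x$ parallel to $e_i$ until $t_i=0$. At that point $\nabla U_i$ is a positive multiple of $e_i$, and $e_i\cdot e_j>0$. By (7) and (5),
$$e_j\cdot\nabla U_i(x)\ge-C\Lambda|t_i|\mu(r_i)\ge-C\ell\Lambda(r_i-r_j)e^{-c(r_i-r_j)}\mu(r_j)\ge-C'\ell\Lambda\mu(r_j),$$
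with $C'$ absolute.

Taking $\ell$ small and then $n$ large, we obtain $|\nabla W_n(x)|\ge c\Lambda\mu(r_j)$. By (7) and the bound for distant indices, $|\partial^\beta W_n|\le C_\beta\Lambda^{|\beta|}\mu(r_j)$ on $B(x,n^{-2})$. The lower bound thus persists on this ball, with a smaller $c$. Together with (9), this proves (d). ∎

## 4. Proof of Proposition A

**Lemma 3.** *There is an absolute constant $C_1$ such that, for every $M\ge2$, there are a harmonic polynomial $H$ and radii $R'\in[2,3]$, $R''\in[7,8]$ satisfying:*

- *$\nabla H=0$ and $D^2H=0$ on $Z(M)$;*
- *$|H|\le\exp(M^{C_1})$ on $B(0,20)$;*
- *$|\nabla H|\ge\exp(-M^{C_1})$ on the spheres of radii $R'$ and $R''$.*

**Proof.** Call a number *controlled* if its modulus is at most $\exp(M^C)$ for an absolute constant $C$. Let $P_N$ be the Legendre polynomials. The harmonic polynomials $S_N=2^N|x|^NP_N(x_3/|x|)$ are invariant under rotations about the $x_3$-axis. Their coefficients are integers bounded by $C^N$.

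Put $d=10M^2$ and seek $H=\sum_{N=1}^d\alpha_NS_N$. The vanishing of $\nabla H$ and $D^2H$ at the points $(4+j/M,0,i/M)$ amounts to $9M^2<d$ homogeneous linear equations. After multiplication by $M^d$, their coefficients are controlled integers. Cramer's rule gives a nonzero solution in controlled integers. This proves the first two assertions.

The critical set of $H$ in the plane $x_2=0$ contains no arc. An arc on the axis would force all $\alpha_N=0$. An arc off the axis would rotate to a surface of critical points, making $H$ constant by Cauchy uniqueness. This real algebraic set is therefore finite.

A real plane variety defined by polynomials of degree at most $d$ has at most $d(2d-1)$ components [14]. So one of the radii $R'=2+i/(2d^2)$, $0\le i\le2d^2$, gives a sphere without critical points.

On that sphere, a controlled positive integer multiple of $|\nabla H|^2$ equals $P(x_3/R')$. Here $P$ is a polynomial of degree at most $2d$, has controlled integer coefficients, and is positive on $[-1,1]$. If its minimum is attained at an endpoint, the minimum is at least $1$.

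Otherwise the minimum is attained at a root $s_0$ of $P'\not\equiv0$. Let $a$ be the leading coefficient of $P'$. Then $a^{2d}P(s_0)$ is a nonzero algebraic integer of degree at most $2d$. Its conjugates are controlled, because all roots of $P'$ are. Their product has modulus at least $1$, so $1/P(s_0)$ is controlled. The same argument gives $R''$. ∎

We now construct $h$. Choose an even integer $K\ge M_0^{2C_1}$. Then choose $\ell$ as in Lemma 2 with $3\ell\le e^{-10K}$. Put
$$r_k=16^{-k},\qquad n_k=K^k,\qquad 16^{\gamma}=\sqrt K,\qquad \Gamma_j=\mathbb Re_j .$$
On $r_{k+1}\le|x|\le r_{k-1}$, the quantity $\log(1/\kappa)$ is comparable to $\sqrt{n_k}$. A function is therefore negligible if, on these shells, its $\beta$-th derivative is $O(e^{-n_k+C_\beta\sqrt{n_k}})$ for each $\beta$.

Let $H_k,R_k',R_k''$ be given by Lemma 3 for $M=M_0^k$, and note that $M^{C_1}\le\sqrt{n_k}$. Define
$$V_k(x)=e^{-n_k}W_{n_k}(x/r_k),\qquad Q_k(x)=e^{-10n_k}H_k(x/r_k).$$

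We use two kinds of *layers*:

- the $r_kn_k^{-2}$-neighborhood of $\partial(r_k\mathcal O)$;
- the $r_ke^{-3\sqrt{n_k}}$-neighborhoods of the spheres of radii $r_kR'_k$ and $r_kR''_k$.

On layers of the second kind, $|\nabla H_k|(x/r_k)\ge\frac12e^{-\sqrt{n_k}}$ for large $k$.

Let $\eta_k$ be a smoothed indicator function of $r_k\mathcal O$. Let $\xi_k$ be a smoothed indicator function of $\{r_{k+1}R''_{k+1}<|x|<r_kR'_k\}$. Choose them so that their gradients are compactly supported in the layers and their $\beta$-th derivatives are $O(e^{C_\beta\sqrt{n_k}})$. For a large $k_0$, let $B=B(0,6r_{k_0})$ and
$$h=\sum_{k\ge k_0}\big(\xi_kV_k+(\eta_{k-1}-\eta_k)Q_k\big).$$
This sum is locally finite away from $0$. Near $Z_k$ it equals $Q_k$, so it remains to check admissibility.

**(A3)** follows from Lemma 2(a), since each row has an even number of poles and starts with the same sign.

**(A2).** For a pole $p$ of $V_k$, the radius $\rho_p$ is comparable to $r_k^2n_k^{-5}$. Hence the balls $B(p,10\rho_p)$ are disjoint and miss the layers. The charge is $q_p=e^{-n_k}r_kq$, with $|q|\ge5^{-n_k}$. Near $p$, both $Q_k$ and $Q_{k+1}$ are $O(e^{-10n_k+C\sqrt{n_k}})$. So Lemma 2(c) gives
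$$|h_p|\le Cn_k^3|q_p|/r_k\le|q_p|/(100\rho_p).$$

**(A1).** The function $V_k$ has $2Jn_k$ charges, each of size at most $e^{-n_k}$. Together with the bound on $H_k$, this shows that $h$ is negligible on $D$. Outside the layers, $h$ is harmonic. In each layer write $h=h^0+h^1$ as follows.

| Layer around | $h^0$ | $h^1$ |
|---|---|---|
| $\partial(r_k\mathcal O)$ | $V_k$ | $\eta_kQ_{k+1}+(1-\eta_k)Q_k$ |
| sphere of radius $r_kR_k'$ | $Q_k$ | $\xi_kV_k$ |
| sphere of radius $r_{k+1}R''_{k+1}$ | $Q_{k+1}$ | $\xi_kV_k$ |

In the first case Lemma 2(d) applies, and in particular $|\nabla V_k|\ge e^{-9n_k}$. For the other two cases, Lemma 2(b) gives $|V_k|\le Je^{-20Kn_k}$ whenever $|x|\le0.6r_k$ or $|x|\ge1.5r_k$. Thus in all three cases $h^0$ is harmonic, $\nabla h^0\neq0$, and
$$|\partial^\beta h^0|\le e^{C_\beta\sqrt{n_k}}|\nabla h^0|,\qquad |\partial^\beta h^1|\le e^{-n_k+C_\beta\sqrt{n_k}}|\nabla h^0| .$$
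Set $\mathbf b=(\Delta h^1)\nabla h/|\nabla h|^2$ in the layers and $\mathbf b=0$ elsewhere. This field is smooth, and $\Delta h=\mathbf b\cdot\nabla h$. The last display shows that it is negligible. ∎

## 5. Correcting the calibration

On $\mathbb C^3$, with $z=x+iy$, let
$$\omega=\sum_j dx_j\wedge dy_j,\qquad \Omega=dz_1\wedge dz_2\wedge dz_3,\qquad \varphi_0=\operatorname{Re}\Omega .$$
Call a real $3$-plane *special* if $\omega$ and $\operatorname{Im}\Omega$ vanish on it. By Harvey–Lawson [8], $\varphi_0$ has comass one and calibrates every special plane, suitably oriented. The graph of $\nabla\Phi$ is special exactly when
$$\Delta\Phi=\det D^2\Phi.\tag{10}$$

A *frame* is a smooth $GL(6,\mathbb R)$-valued function $G$ such that the $3$-form $z\mapsto G(z)^*\varphi_0$ is closed. This form is a calibration for the metric $|\xi|_g=|G(z)\xi|$. A $3$-fold $\Sigma$ is *$G$-special* if every plane $G(z)T_z\Sigma$ is special. It is then oriented and calibrated by $G^*\varphi_0$.

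For a $3\times3$ matrix $A$, let $\mathcal E(G,A)\in\mathbb R\oplus\mathfrak{so}(3)$ be the pullback of $(\operatorname{Im}\Omega,\omega)$ under $\xi\mapsto G(\xi,A\xi)$. We identify forms with numbers and matrices so that
$$\mathcal E(I,A)=(\operatorname{tr}A-\det A,\ A-A^T).$$
The graph of $v$ is $G$-special exactly when $\mathcal E(G(x,v),Dv)=0$.

Part (b) of the next lemma is our calibrated counterpart of the two-sheet metric formula in [4].

**Lemma 4.** *There is $\varepsilon_0>0$ such that the following hold for any gauge $\nu$ on an open set $D\subset\mathbb R^3$. The conclusions hold over the part of $D$ where $\nu$ is sufficiently small.*

*(a) Suppose $v:D\to\mathbb R^3$ is moderate, $|Dv|\le\varepsilon_0$, and $\mathcal E(I,Dv)$ is negligible. Then its graph is $G$-special for a frame $G$ such that $G-I$ is negligible and supported in*
$$\{x\in\operatorname{spt}\mathcal E(I,Dv),\ |y-v(x)|\le\nu(x)\}.$$

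*(b) Suppose $G$ is a frame, that $G-I$, $v$ and $u$ are negligible, and that the graph of $v$ is $G$-special. Suppose also that*
$$\mathcal E\big(G(x,v+u),Dv+Du\big)=Nu$$
*for a negligible matrix field $N$. Then the graphs of $v$ and $v+u$ are both $G'$-special for a frame $G'$ such that $G'-G$ is negligible and supported in*
$$\{x\in\operatorname{spt}N,\ |y-v(x)|\le\nu(x)\}.$$

**Proof.** *Linear algebra.* Let $*$ be the Hodge star of $\mathbb R^3_x$. For $w\in\mathbb R^3$ write $*w=\sum_k w_k\,{*dx_k}$. For matrices $C,A$ put
$$\psi(C,A)=\sum_{j,k}C_{jk}\,(dy-A\,dx)_j\wedge *dx_k .$$

The orbit of $\varphi_0$ under $GL(6,\mathbb R)$ is open in the space of $3$-forms (see Hitchin [9]). So $G\mapsto G^*\varphi_0$ is a submersion at $I$. Direct substitution shows that its differential sends the infinitesimal shear $(x,y)\mapsto(0,Sx)$ to $\psi(C,0)$, where
$$C=S^T-(\operatorname{tr}S)I.$$
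The map $S\mapsto C$ is invertible, with $\operatorname{tr}S=-\frac12\operatorname{tr}C$ and $S-S^T=C^T-C$.

By the inverse function theorem, there is a smooth map $\Psi$, defined on small $3$-forms, such that $\Psi(0)=I$ and $\Psi(\psi)^*\varphi_0=\varphi_0+\psi$. We can choose it so that its differential at $0$ sends each $\psi(C,0)$ to the corresponding shear.

For $X\in\mathfrak{so}(3)$, the matrix $e^{iX}\in SL(3,\mathbb C)$ preserves $\varphi_0$. Define
$$\mathcal G(G,\psi,X)=e^{iX}\,\Psi\big((G^{-1})^*\psi\big)\,G .$$
Then $\mathcal G^*\varphi_0=G^*\varphi_0+\psi$ and $\mathcal G(G,0,0)=G$. Consequently, if $G$ is a frame, so is $\mathcal G(G,d\beta,X)$, for any $2$-form $\beta$ with $d\beta$ small and any smooth field $X$. The function
$$\mathcal D(G,A;C,X)=\mathcal E\big(\mathcal G(G,\psi(C,A),X),A\big)-\mathcal E(G,A)$$
vanishes when $(C,X)=0$. Its differential in $(C,X)$ at $(I,0;0,0)$ is
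$$(C,X)\mapsto\big(-\tfrac12\operatorname{tr}C,\ C^T-C+2X\big).\tag{11}$$

Below, $\eta=y-v(x)$ and $\hat\chi=\chi(|\eta|^2/\nu^2)$. The function $\hat\chi$ and its products with polynomials in $\eta$ are moderate.

*(a)* By (11) and the implicit function theorem, the equation $\mathcal D(I,A;cI,X)=-E$ has a solution $(c,X)$ depending smoothly on small $(A,E)$. This solution vanishes when $E=0$. Substituting $A=Dv$ and $E=\mathcal E(I,Dv)$ gives negligible functions $c(x)$ and $X(x)$.

Let $\beta=\hat\chi\,c\,{*\eta}$. At points of the graph, $d\beta=\psi(cI,Dv)$. So $G=\mathcal G(I,d\beta,\hat\chi X)$ has the required properties.

*(b)* We seek functions $a,a'$ of $x$ with values in $\mathbb R^3$, and $X^0,X^1$ with values in $\operatorname{Hom}(\mathbb R^3,\mathfrak{so}(3))$. We then set $G'=\mathcal G(G,d\beta,X)$, where
$$\beta=\hat\chi\,\big[(a\cdot\eta)\,{*(\eta-u)}+(a'\cdot(\eta-u))\,{*\eta}\big],\qquad X=\hat\chi\,\big[X^0(u-\eta)+X^1\eta\big].$$
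Where $\nu$ is small, $\hat\chi=1$ near both graphs. No derivative of $a$ or $a'$ appears in $d\beta$ at points of either graph. In fact, $d\beta=\psi(C^0,Dv)$ at $\eta=0$ and $d\beta=\psi(C^1,Dv+Du)$ at $\eta=u$, where
$$C^0=-a\otimes u-(a'\cdot u)I,\qquad C^1=(a\cdot u)I+a'\otimes u.$$

Let $G_0,G_1$ be the values of $G$ on the two graphs, and let $A_0,A_1$ be their slopes. We must solve
$$\big(\mathcal D(G_0,A_0;C^0,X^0u),\ \mathcal D(G_1,A_1;C^1,X^1u)\big)=(0,-Nu).\tag{12}$$

Regard $\mathsf p=(G_0,G_1,A_0,A_1,u)$ and $\mathsf a=(a,a',X^0,X^1)\in\mathbb R^{24}$ as independent variables. The left side $\mathcal F$ of (12) vanishes when $u=0$ and when $\mathsf a=0$. Therefore $\mathcal F=\mathcal M(\mathsf p,\mathsf a)u$, where
$$\mathcal M=\int_0^1\partial_u\mathcal F(G_0,G_1,A_0,A_1,su,\mathsf a)\,ds\in\operatorname{Hom}(\mathbb R^3,\mathbb R^8)\cong\mathbb R^{24}$$
is smooth and $\mathcal M(\mathsf p,0)=0$. At $\mathsf p=(I,I,0,0,0)$, formula (11) shows that $\mathcal M$ is the linear map
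$$u\mapsto\Big(\tfrac12(a+3a')\cdot u,\ \ (C^0)^T-C^0+2X^0u,\ \ -\tfrac12(3a+a')\cdot u,\ \ (C^1)^T-C^1+2X^1u\Big).$$
This depends linearly and bijectively on $\mathsf a$. Indeed, the scalar entries determine $a$ and $a'$, and the other two entries then determine $X^0$ and $X^1$.

The implicit function theorem now solves $\mathcal M(\mathsf p,\mathsf a)=(0,-N)$ by a smooth function $\mathsf a(\mathsf p,N)$ with $\mathsf a(\mathsf p,0)=0$. Substituting the given functions of $x$ produces a negligible solution of (12), supported in $\operatorname{spt}N$. ∎

## 6. Proof of Proposition B

Throughout, we work sufficiently near the origin, and all estimates are uniform in $p$. By (A1) and (A2), $q_p=O(\kappa(p)^j)$ for every $j$. Let $\chi_p$ be a translate and dilate of a fixed cutoff function, equal to $1$ on $B(p,2\rho_p)$ and compactly supported in $B(p,3\rho_p)$.

### Step 1. Necks with prescribed charges

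For $0<\delta\le1$ let $(\lambda_1,\lambda_2,\lambda_3)=(1,\delta,\delta)$, and put
$$\vartheta_j(s)=\delta\int_{-\infty}^s\frac{dt}{(\lambda_j+t^2)\sqrt{(t^2+\delta)^2+t^2+2\delta}},$$
$$L_\delta=\Big\{\big(\sqrt{\lambda_j+s^2}\,e^{i\vartheta_j(s)}\xi_j\big)_{j=1}^3:\ s\in\mathbb R,\ \xi\in S^2\Big\}.$$
This is a Lawlor neck ([12]; see also [10, Chapter 8]). It is a properly embedded special submanifold, asymptotic to two planes, and $\sum_j\vartheta_j(\infty)=\pi$. The angle $\theta(\delta)=\vartheta_1(\infty)$ satisfies $c\delta\le\theta(\delta)\le3\sqrt\delta$, directly from the integral.

As $s\to-\infty$,
$$\vartheta_j=\tfrac\delta3|s|^{-3}(1+O(s^{-2})),\qquad x_j=|s|\xi_j(1+O(s^{-2})),\qquad y_j=x_j\tan\vartheta_j.$$
The error terms are smooth functions of $(s^{-2},\delta)$ up to $s^{-2}=0$ and $\delta=0$. So, outside a ball independent of $\delta$, this end is a graph
$$y=\frac\delta3\frac{x}{|x|^3}+O(\delta|x|^{-4}),$$
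with corresponding estimates for all derivatives. The other end is its image under the isometry $z_j\mapsto e^{i\vartheta_j(\infty)}\bar z_j$.

When discussing a line $\Gamma$ among the $\Gamma_j$, we rotate by $SO(3)\subset SU(3)$ to make it the $x_1$-axis. We then use the *side coordinates*
$$\tilde x=(t,w)=(x_1,y_2,y_3),\qquad \tilde y=(y_1,-x_2,-x_3).$$
This coordinate change is unitary with determinant $-1$. It preserves special planes and frames, so Lemma 4 applies in side coordinates as well.

For a pole $p\in\Gamma$ set
$$\delta_p=\kappa(p)^{1/2},\qquad \sigma_p=(3|q_p|/\delta_p)^{1/3},\qquad \theta_p=-\operatorname{sgn}(q_p)\,\theta(\delta_p).$$
Then $\sigma_p=O(\kappa(p)^j)$ for every $j$. Let $L_p=p+\sigma_pL_{\delta_p}$ if $q_p<0$, and let $L_p$ be the complex conjugate of this surface if $q_p>0$.

The first end of $L_p$ contains a graph $y=Y_p(x)$ over $|x-p|\ge\rho_p$. The second contains a graph $\tilde y=\tilde Y_p(\tilde x)$ over $|\tilde x-p|\ge\rho_p$. They satisfy
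$$Y_p=\nabla\frac{q_p}{|x-p|}+O\Big(\frac{|q_p|\sigma_p^2}{|x-p|^{4}}\Big),\tag{13}$$
$$\tilde Y_p=\Big((t-p)\tan\theta_p,\ -w\tan\frac{\theta_p}2\Big)+O\Big(\frac{\sigma_p^3}{|\tilde x-p|^2}\Big),\tag{14}$$
with corresponding estimates for derivatives.

Call the rest of $L_p$ its *core*. The core lies within distance $\frac32\rho_p$ of $p$. By the monotonicity formula, its volume is at most $C\rho_p^3$.

### Step 2. A side sheet with plateaus

Fix $\Gamma$. We join the second ends of all its necks into one sheet.

By (A3), the affine functions $(t-p)\tan\theta_p$ belonging to two consecutive poles have the same sign between those poles. We can therefore choose a smooth function $\phi(t)$ as follows.

- For $|t-p|\le3\rho_p$, it equals $(t-p)\tan\theta_p$.
- Outside the intervals $|t-p|<4\rho_p$, it equals $\pm\kappa(t)^{1/2}$, with the matching sign.
- In between, it is a convex combination of the two, formed with a cutoff at scale $\rho_p$.

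Then $\phi$ vanishes to infinite order at $0$, and
$$|\phi(t)|\ge c|t|^{10\gamma+2}\kappa(t)^{1/2}\qquad\text{if }|t-p|\ge\rho_p/2\text{ for all poles }p\in\Gamma.\tag{15}$$

For $\Phi=F(t,\tau)$ with $\tau=|w|^2/2$, equation (10) becomes
$$F_{tt}+2F_\tau+2\tau F_{\tau\tau}=F_\tau\big(F_{tt}(F_\tau+2\tau F_{\tau\tau})-2\tau F_{t\tau}^2\big).$$
We solve it by a formal series $\sum_k F_k(t)\tau^k$. The equation of order zero holds with
$$F_0=\int_0^t\phi,\qquad F_1=-\tan\big(\tfrac12\arctan\phi'\big).$$
For $k\ge1$, the equation of order $k$ expresses $2(k+1)^2(1-\phi'F_1)F_{k+1}$ as a polynomial, without constant term, in the earlier coefficients and their derivatives. Since $1-\phi'F_1\ge1$, this determines smooth functions $F_k$, all vanishing to infinite order at $0$. On an interval where $\phi'$ is constant, $F_0+F_1\tau$ is an exact solution, so $F_k=0$ there for $k\ge2$.

As in Borel's lemma, choose $\epsilon_k\downarrow0$ so fast that
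$$F=F_0+F_1\tau+\sum_{k\ge2}F_k(t)\tau^k\chi(\tau/\epsilon_k)$$
converges in $C^\infty$ for $\tau\ge0$. This function vanishes to infinite order on $t=0$. Hence
$$\Phi(t,w)=\chi(|w|^2/t^2)\,F(t,|w|^2/2)$$
is smooth, vanishes to infinite order on $t=0$, and is supported in $|w|\le|t|$. Its error in (10) vanishes to infinite order on $w=0$. On $B(p,3\rho_p)$, the gradient $\nabla\Phi$ is exactly the affine map in (14).

Summing over the poles on $\Gamma$, define
$$\tilde v=\nabla\Phi+\sum_p\chi_p(\tilde Y_p-\nabla\Phi)\quad\text{on }\tilde D=\{\tilde x\ne0:\ |\tilde x-p|>\rho_p\text{ for all poles }p\in\Gamma\}.$$
We call its graph the *side sheet* of $\Gamma$.

On $\tilde D$ use the gauge $\tilde\nu=(|w|^4+\kappa(t)^2)^{1/2}$. The map $\tilde v$ is moderate and has small slope. By the properties of $\Phi$ and by (14), $\mathcal E(I,D\tilde v)$ is negligible for this gauge. Lemma 4(a) gives a frame for which the side sheet is special. This frame differs from $I$ only where
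$$|w|\le|t|,\qquad |\tilde y-\tilde v|\le\tilde\nu,\qquad |\tilde x-p|\ge2\rho_p\ \text{ for all poles }p\in\Gamma.\tag{16}$$

### Step 3. The two main sheets

We return to the original coordinates and the gauge $\kappa$.

First we replace $h_p$ by an exact solution of (10). The function $k(\xi)=\rho_p^{-2}h_p(p+\rho_p\xi)$ is harmonic on $B(0,10)$ and bounded by $\epsilon=|q_p|\rho_p^{-3}$. Let $\Delta^{-1}$ be the Dirichlet solution operator on $B(0,8)$. By Schauder estimates, the map $k'\mapsto\Delta^{-1}\det D^2(k+k')$ is a contraction on a ball of radius $C\epsilon^3$ in $C^{2,1/2}$.

Let $k'$ be its fixed point, so that $k+k'$ solves (10). Differentiating this uniformly elliptic equation gives interior bounds $C_j\epsilon$ for all derivatives of $k+k'$. The equation for $k'$ then gives $\|k'\|_{C^j(B(0,5))}\le C_j\epsilon^3$. Scaling back, we obtain a solution $\hat h_p$ of (10) on $B(p,5\rho_p)$ such that
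$$(\hat h_p-h_p)/q_p\quad\text{is negligible.}\tag{17}$$

Next we define $\mathsf M$. For a small symmetric matrix $A$, let $s(A)$ be the smooth solution near $\frac13$ of
$$3s=\det(I+s\operatorname{cof}A).$$
Take $A=D^2h$ and $\mathsf M=I+s(A)\operatorname{cof}A$. Then $\mathsf M-I$ is negligible. The matrix $\mathsf MA=A+s(\det A)I$ is symmetric, and its trace is $\operatorname{tr}A+\det(\mathsf MA)$. By (A1),
$$\mathcal E(I,\mathsf MD^2h)=(\mathbf b\cdot\nabla h,\,0).\tag{18}$$

The *main sheets* are the graphs of
$$v=-\sum_p\chi_p\nabla\hat h_p\quad\text{over }B\setminus\{0\},\qquad v^+=\sum_p\chi_pY_p+\Big(1-\sum_p\chi_p\Big)\mathsf M\nabla h\quad\text{over }D.$$
Near a pole, the regular part of $h$ is thus carried by the sheet without a neck. This lets us use the Lawlor neck without perturbing it.

Both maps are negligible on $D$. Over $|x-p|<2\rho_p$ both graphs are special, since (10) is odd in $\Phi$. Lemma 4(a) gives a frame $G$ for which the graph of $v$ is special. It equals $I$ except over the shells $2\rho_p\le|x-p|\le3\rho_p$. Put
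$$u=v^+-v,\qquad E=\mathcal E(G(x,v^+),Dv^+).$$

**Claim.** *We have $E=Nu$ on $D$, where $N$ is negligible and vanishes for $|x-p|<2\rho_p$.*

Outside the balls $\overline B(p,3\rho_p)$, we have $G=I$, $v=0$ and $u=\mathsf M\nabla h$. Therefore
$$Du=\mathsf MD^2h+(D\mathsf M)\mathsf M^{-1}u .$$
Both $D\mathsf M$ and $\mathbf b$ are negligible. So (18) and the fundamental theorem of calculus give $E=N_0u$ with $N_0$ negligible. No division by $u$ is needed here.

Now consider an annulus $\rho_p<|x-p|<5\rho_p$. By (A2) and the gradient estimate for $h_p$, the field $\nabla h/q_p$ is moderate there and has length at least $1/(30\rho_p^2)$. Also,
$$u=\chi_p(Y_p+\nabla\hat h_p)+(1-\chi_p)\mathsf M\nabla h.$$
By (13) and (17), $(u-\nabla h)/q_p$ is negligible. In particular $|u/q_p|\ge1$.

Since $\mathcal E(G(x,v),Dv)=0$, integration along $v+su$, $0\le s\le1$, gives
$$E=(\operatorname{tr}Du,\ Du-Du^T)+R_1u+R_2Du$$
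with negligible coefficients $R_1,R_2$. The first term vanishes if $u$ is replaced by $\nabla h$, because $h$ is harmonic on the annulus. Hence $E/q_p$ is negligible, and so is
$$N_1=\frac{(E/q_p)\otimes(u/q_p)}{|u/q_p|^2}.$$
We have $E=N_1u$, and $N_1=0$ for $|x-p|<2\rho_p$. Interpolating between $N_1$ and $N_0$ in $4\rho_p<|x-p|<5\rho_p$ proves the claim.

Lemma 4(b) now gives a frame $G'$ for which both main sheets are special. The difference $G'-I$ is negligible and vanishes over the balls $B(p,2\rho_p)$. Its support, and both main sheets over $D$, lie in
$$\mathcal N=\{(x,y):\ x\in D,\ |y|\le2\kappa(x)\}.$$

### Step 4. The corrections do not interfere

On the side sheet of $\Gamma$, on the cores of its necks, and on the set (16), we have $\operatorname{dist}(x,\Gamma)=O(|x|^2)$. Also $x\neq0$ on (16). So, near the origin, the correction belonging to one line misses the sheets, cores and corrections belonging to every other line.

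It follows that no correction meets the open six-dimensional ball of radius $2\rho_p$ about a pole. This ball contains the core of $L_p$ and the graph of $v$ over $\overline B(p,\rho_p)$.

It remains to show that $\mathcal N$ misses the set $\{\tilde x\in\tilde D,\ |\tilde y-\tilde v|\le\tilde\nu\}$, which contains both the side sheet and the set (16). Suppose a point lies in both.

Then $|w|,|y_1|\le2\kappa(x)$. Hence $|(x_2,x_3)|\le|\tilde v|+\tilde\nu=O(|x|^j)$ for every $j$, which implies $\kappa(x)\le2\kappa(t)$. The first component of $\tilde v$ is $\phi(t)+O(|w|)+O(\kappa(t))$, and it differs from $y_1$ by at most $\tilde\nu$. Therefore
$$|\phi(t)|\le C\kappa(t).$$
On the other hand, $|\tilde x-p|>\rho_p$ and $|w|\le4\kappa(t)$ imply $|t-p|\ge\rho_p/2$ for every pole on $\Gamma$. This contradicts (15) for small $t$.

We may thus combine $G'$ and the side frames into one frame, equal to $I$ off their disjoint supports. Every derivative of its difference from $I$ is $O(|z|^j)$ for all $j$. It therefore extends smoothly across $0$, and its $3$-form is closed there by continuity. This gives the metric and the calibration.

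### Step 5. The current

The main sheets, the side sheets and the cores fit together smoothly. In a small punctured ball $\mathbf B\setminus\{0\}$, they form a properly immersed $3$-manifold without boundary, which is special for our frame. Orient it by the calibration, and let $T$ be integration over it.

There are $J+2$ graphs, all of bounded slope. The cores have volume at most $C\rho_p^3$, and the balls $B(p,\rho_p)\subset\mathbb R^3$ are disjoint. Hence $\|T\|(\mathbf B_r)\le Cr^3$.

For a smooth $2$-form $\alpha$ compactly supported in $\mathbf B$, Stokes' theorem away from $0$ gives
$$T(d\alpha)=T\big(d(\chi(|z|^2/r^2)\alpha)\big)=O(r^2).$$
Letting $r\to0$ shows that $T$ has no boundary in $\mathbf B$. By slicing, its restriction to almost every smaller concentric ball is an integral current.

Finally, let $(x,0)$ be as in the statement. By Step 4, only the two main sheets come near this point. There $v=0$ and $v^+=\mathsf M\nabla h$. This proves Proposition B and completes the proof of Theorem 1. ∎
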